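\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
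\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The Plancherel formula for complex homogeneous spaces]{The discrete series and the support of the Plancherel measure for complex homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a complex reductive group, $H$ any algebraic subgroup and $\omega$ any unitary representation of $H$. We decide when $L^2(G/H,\omega)$ has discrete spectrum, and we determine the support of its Plancherel measure. Discrete spectrum occurs only if $H$ is parabolic. The support equals that of an explicit parabolically induced representation, which depends only on the restriction of $\omega$ to a certain reductive subgroup of $H$. For complex spherical spaces with an invariant measure we obtain the complete decomposition of $L^2(G/H)$. This proves the local $L^2$-conjecture of Sakellaridis and Venkatesh for these spaces.\\
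The main tool is a positive commutator built from a plurisubharmonic function which the holomorphic Casimir operator maps to a constant.
\end{abstract}

\maketitle

\section*{Introduction}

Frahm, \'Olafsson and {\O}rsted \cite{FOO} showed that every holomorphic discrete series representation of a Hermitian group $G$ occurs discretely in $L^2(G/N,\omega)$. Here $N$ is the unipotent radical of a maximal parabolic subgroup and $\omega$ is a suitable, possibly infinite-dimensional, unitary representation of $N$. Their theorem belongs to a basic problem of harmonic analysis: to decompose $L^2(G/H,\omega)$ for a reductive group $G$, a subgroup $H$ and a unitary representation $\omega$ of $H$. Complete solutions have required strong assumptions on $H$ and $\omega$. Even for spherical spaces and trivial $\omega$, the general Plancherel theorem \cite{DKKS21} is stated in terms of discrete series which it does not determine.

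This paper treats complex groups $G$. We allow every algebraic subgroup $H$ and every unitary representation $\omega$. In particular, $H$ need not be reductive or unimodular, and multiplicities may be infinite. Our goals are to
\begin{itemize}
\item decide when $L^2(G/H,\omega)$ has an irreducible subrepresentation,
\item find the support of the Plancherel measure of $L^2(G/H,\omega)$,
\item find the full decomposition of $L^2(G/H)$ when $G/H$ is spherical.
\end{itemize}

Throughout, $G$ is a connected complex reductive group, regarded as a real Lie group. Algebraic subgroups are complex algebraic and may be disconnected.

\subsection*{The discrete spectrum}

Parabolic induction from an irreducible unitary representation of a Levi factor gives a finite sum of irreducible representations. Our first result says that discrete spectrum arises in no other way.

\begin{thmalph}[see Theorem~\ref{thm:discrete}]\label{thm:A}
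The representation $L^2(G/H,\omega)$ has an irreducible subrepresentation if and only if $H$ is parabolic and $\omega$ has an irreducible subrepresentation which is trivial on the unipotent radical of $H$.
\end{thmalph}

The proof uses the two commuting halves, holomorphic and antiholomorphic, of the action of $\fg$. Let $\Omega$ and $\overline\Omega$ be their Casimir operators. From a divisor in $G/H$ which is stable under a Borel subgroup we construct a plurisubharmonic function $a$ such that $\Omega a$ is constant. Up to a constant factor, the double commutator $[\overline\Omega,[\Omega,a]]$ is then the Dirichlet form of the Levi form of $a$, with no lower order terms. This form vanishes on an irreducible subrepresentation, which forces its vectors to have extra invariance.

\subsection*{The support of the Plancherel measure}

The local structure theorem attaches to $X=G/H$ a parabolic subgroup $P=LU$ and a subgroup $L_0$ with $[L,L]\subseteq L_0\subseteq L$ (see Section~\ref{sec:local}). After conjugating $H$ we have $L_0=P\cap H$. If $X$ is quasi-affine, then $L_0$ is the generic stabilizer of $H$ on $(\fg/\fh)^*$. Let $\overline P=L\overline U$ be the opposite parabolic subgroup.

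\begin{thmalph}[see Theorem~\ref{thm:support} and Corollary~\ref{cor:scalar}]\label{thm:B}
For every $H$ and every $\omega$, the representations
$$ L^2(G/H,\omega) \qquad\mbox{and}\qquad \Ind_{L_0\overline U}^G\big(\omega|_{L_0}\otimes1\big) $$
have the same support in $\widehat G$. In particular, the support of $L^2(G/H)$ consists of the irreducible summands of the representations $\pi_\chi=\Ind_{\overline P}^G\chi$, where $\chi$ runs through the unitary characters of the torus $A_X=L/L_0$.
\end{thmalph}

This covers the generalized Whittaker spaces of complex groups (see Example~\ref{ex:Whittaker}). Even for trivial $\omega$, the proof applies Theorem~\ref{thm:A} to other subgroups and to arbitrary unitary representations of them.

\subsection*{The Plancherel formula for spherical spaces}

Recall that $X$ is spherical if a Borel subgroup has an open orbit in $X$. Let $W_X$ be the little Weyl group of $X$, which acts on $A_X$.

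\begin{thmalph}[see Theorem~\ref{thm:spherical} and Corollary~\ref{cor:mult}]\label{thm:C}
If $X=G/H$ is spherical and carries an invariant measure, then
$$ L^2(X)\simeq\int^\oplus_{\widehat{A}_X/W_X}\pi_\chi\,d\chi, $$
where $d\chi$ is the class of the Haar measure of $\widehat A_X$.
\end{thmalph}

Where the dual group of $X$ is defined, this is the decomposition conjectured by Sakellaridis and Venkatesh \cite[\S16.2]{SV17}, for the field $\C$ (see Remark~\ref{rem:SV}).

\subsection*{Relation to other work}

The idea that harmonic analysis on complex homogeneous spaces should be governed by horospheres goes back to Gelfand and Graev \cite{GG59}. For symmetric spaces and trivial $\omega$, our results follow from the classification of the discrete series \cite{OM84} and the Plancherel theorem \cite{Del98,BS05}. For $\GL(n)$, Venkatesh \cite{Ven05} described the effect of induction from smaller general linear groups, up to tempered factors.

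For general $H$, the closest results concern trivial $\omega$. Benoist and Kobayashi \cite{BK23} characterized the complex spaces for which $L^2(G/H)$ is tempered; in Theorem~\ref{thm:B} this is the case where $P$ is a Borel subgroup. Harris and Oshima \cite{HO24} studied the asymptotic behaviour of the support by means of the moment map, also for real groups. Theorem~\ref{thm:B} gives the support itself. For real spherical spaces, a sufficient condition for the existence of discrete series is proved in \cite{DKKS21}, and its necessity is conjectured in \cite{KKOS20}. Theorem~\ref{thm:A} settles this conjecture for complex spaces, spherical or not (see Remark~\ref{rem:KKOS}).

Theorem~\ref{thm:C} combines Theorem~\ref{thm:A} with the Bernstein decomposition of Delorme, Knop, Kr\"otz and Schlichtkrull \cite{DKKS21}. The exact multiplicities come from the description of the most continuous spectrum by Kuit and Sayag \cite{KS22}. What is new is that there is no other spectrum.

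Excluding eigenvalues by a positive commutator is a classical method in the theory of Schr\"odinger operators, see \cite{Mou81}. Logarithmic derivatives of highest weight functions appear in Knop's work \cite{Kno94}. The easier inclusion in Theorem~\ref{thm:B}, Proposition~\ref{prop:lower}, is a degeneration argument of a familiar kind, compare \cite{BK23}.

Two questions are left open. Outside the setting of Theorem~\ref{thm:C} we determine neither the class of the Plancherel measure nor the multiplicities. We also prove nothing for other real forms, where Theorem~\ref{thm:A} is false by \cite{FOO}.

\subsection*{Structure of the paper}

Section~\ref{sec:prelim} collects standard facts on induced representations. The positive commutator is constructed in Section~\ref{sec:commutator}, and Theorem~\ref{thm:A} is deduced from it in Section~\ref{sec:discrete}. Section~\ref{sec:support} contains the proof of Theorem~\ref{thm:B} and some examples. Theorem~\ref{thm:C} is proved in Section~\ref{sec:spherical}.

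\section{Induced representations of complex groups}\label{sec:prelim}

This section fixes notation and lists the general results that we use. References are \cite{Wal} for reductive groups and \cite{Dix77,Wil07} for weak containment. All Hilbert spaces are separable.

\subsection{Holomorphic and antiholomorphic derivatives}

Fix a Borel subgroup $B\subseteq G$ and a maximal torus $T\subseteq B$. Let $(\cdot,\cdot)$ be the trace form of a faithful algebraic representation of $G$. It is non-degenerate on the Lie algebra of every reductive algebraic subgroup. The orthogonal complement of a parabolic subalgebra is the Lie algebra of the unipotent radical. Choose a basis $X_1,\ldots,X_n$ of $\fg$ over $\C$ with $(X_j,X_k)=\delta_{jk}$.

For a smooth representation $\pi$ of $G$ and $\xi\in\fg$ put
$$ \partial_\xi=\tfrac12\big(d\pi(\xi)-i\,d\pi(i\xi)\big),\qquad \overline\partial_\xi=\tfrac12\big(d\pi(\xi)+i\,d\pi(i\xi)\big). $$
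The first is linear in $\xi$, the second is antilinear, and $[\partial_\xi,\overline\partial_\eta]=0$. We abbreviate $\partial_j=\partial_{X_j}$ and $\overline\partial_j=\overline\partial_{X_j}$, and set
$$ \Omega=\sum_j\partial_j^2,\qquad \overline\Omega=\sum_j\overline\partial_j^{\,2}. $$
Both lie in the center $\calZ(G)$ of the complexified enveloping algebra of the real Lie algebra $\fg$. On functions and distributions on $G$, these symbols refer to left translation. For smooth vectors in a unitary representation we have
\begin{equation}\label{eq:adjoint}
\ip{\partial_\xi\phi}{\psi}=-\ip{\phi}{\overline\partial_\xi\psi},\qquad \ip{\Omega\phi}{\psi}=\ip{\phi}{\overline\Omega\psi}.
\end{equation}

By Harish-Chandra, every irreducible unitary representation has an infinitesimal character, and only finitely many share a given one. Hence a unitary representation has an irreducible subrepresentation if and only if it has a non-zero smooth $\calZ(G)$-finite vector.

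\subsection{Systems of imprimitivity}\label{sec:systems}

We realize $L^2(G/H,\omega)=\Ind_H^G\omega$ on the functions $\phi:G\to\calH_\omega$ with
$$ \phi(gh)=\big|{\det}_\R\Ad(h)|_{\fg/\fh}\big|^{1/2}\,\omega(h)^{-1}\phi(g) \qquad (g\in G,\ h\in H) $$
for which the density $\|\phi\|^2$ on $G/H$ is integrable. Smooth vectors are smooth functions \cite{Pou72}.

Let an algebraic group $R$ act on a variety $Y$. An \emph{$R$-system over $Y$} is a non-degenerate representation of the crossed product $C_0(Y)\rtimes R$. Equivalently, it is a unitary representation of $R$ together with a covariant projection-valued measure on $Y$. We write $\prec$ for weak containment, both of representations and of systems. The following facts are standard \cite{Wil07}.
\begin{enumerate}
\item[(S1)] For an algebraic subgroup $S\subseteq R$, induction is an equivalence between unitary representations of $S$ and $R$-systems over $R/S$. It preserves weak containment in both directions.
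\item[(S2)] Since the $R$-orbits in $Y$ are locally closed, an irreducible system lives on a single orbit $Ry$. It is induced from an irreducible representation of the stabilizer $R_y$.
\item[(S3)] A weak containment of systems is preserved by restriction to a closed subgroup, by restriction to an invariant open set whose complement is null for both systems, and by push-forward along a continuous equivariant map.
\end{enumerate}
For (S3), note that in each case the new crossed product maps to the multiplier algebra of the old one.

\begin{lemma}\label{lem:recurrence}
Let $R$ be an algebraic group, $H\subseteq R$ an algebraic subgroup and $S\subseteq R$ a connected normal algebraic subgroup. If $S$ has an eigenvector in $\Ind_H^R\omega$, then $S\subseteq H$. In this case the space of $S$-fixed vectors is $\Ind_H^R(\omega^S)$.
\end{lemma}

\begin{proof}
An eigenvector $\phi$ gives a finite non-zero $S$-invariant measure $\|\phi\|^2$ on $R/H$. The group $S$ is generated by finitely many algebraic subgroups isomorphic to $\C$ or $\C^\times$. A point which is not fixed by such a subgroup has a finite stabilizer in it and a locally closed orbit. It is therefore not recurrent under $1\in\C$, resp.\ $2\in\C^\times$. By Poincar\'e recurrence almost every point is fixed by $S$. Since $S$ is normal, this gives $S\subseteq H$, and the last claim follows.
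\end{proof}

\section{A positive commutator}\label{sec:commutator}

In this section we show that the functions in an irreducible subrepresentation of $L^2(G/H,\omega)$ are invariant under additional right translations. We prove a commutator identity, illustrate it for $\SL(2,\C)$, and then construct the functions to which it applies.

\subsection{The identity}

We call a smooth function $a:G\to\R$ an \emph{escape function} for $G/H$ if
\begin{enumerate}
\item[(E1)] all left derivatives of $a$ of order $\geq1$ are bounded and right $H$-invariant,
\item[(E2)] $a$ is plurisubharmonic, i.e.\ the matrix $a_{jk}=\partial_j\overline\partial_ka$ is positive semidefinite,
\item[(E3)] $\Omega a$ is constant.
\end{enumerate}
By (E1), the operator $D=\sum_j(\partial_ja)\,\partial_j$ preserves the smooth vectors of $L^2(G/H,\omega)$.

\begin{proposition}\label{prop:identity}
For an escape function $a$ and a smooth vector $\phi\in L^2(G/H,\omega)$ we have
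\begin{equation}\label{eq:virial}
\ip{D\overline\Omega\phi}{\phi}-\ip{D\phi}{\Omega\phi}=2\int_{G/H}\sum_{j,k}a_{jk}(g)\,\ip{\partial_j\phi(g)}{\partial_k\phi(g)}.
\end{equation}
If $\phi$ lies in an irreducible subrepresentation, the integrand vanishes identically.
\end{proposition}

\begin{proof}
Since $a$ is real, $\overline\Omega a$ is also constant. Hence $\sum_k\overline\partial_ka_{jk}=\partial_j\overline\Omega a=0$ for every $j$. The Leibniz rule gives
$$ (\overline\Omega D-D\overline\Omega)\phi=\sum_{j,k}\Big((\overline\partial_ka_{jk})\,\partial_j\phi+2a_{jk}\,\overline\partial_k\partial_j\phi\Big)=2\sum_{j,k}\overline\partial_k\big(a_{jk}\,\partial_j\phi\big). $$
Pairing with $\phi$ and using \eqref{eq:adjoint} yields \eqref{eq:virial}.

On an irreducible subrepresentation $\Omega$ acts by a scalar $c$ and $\overline\Omega$ acts by $\overline c$, so the left hand side of \eqref{eq:virial} is zero. The integrand is continuous, and it is non-negative by (E2).
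\end{proof}

\subsection{The case $G=\SL(2,\C)$}

Let $N$ be the group of matrices $n_x=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and let $\omega(n_x)=e^{2i\operatorname{Re}(bx)}$ with $b\in\C$. Identify $G/N$ with $\C^2\setminus\{0\}$ by $z=ge_1$. Then $a=\log\|z\|^2$ is an escape function, because $\Omega$ acts on functions of $z$ as a polynomial in the holomorphic Euler operator. For the standard trace form, \eqref{eq:virial} reads
$$ \ip{D\overline\Omega\phi}{\phi}-\ip{D\phi}{\Omega\phi}=2|b|^2\int_{\C^2}\frac{|\phi|^2}{\|z\|^4}\,dz. $$
So for $b\neq0$ the Whittaker space $L^2(G/N,\omega)$ has no discrete spectrum.

\subsection{The general case}\label{sec:general}

In general the logarithm of a norm does not satisfy (E3), and we use an average of logarithms instead. Let $V$ be an irreducible algebraic representation of $G$, let $v\in V$ span an $H$-stable line, and let $v^*\in V^*$ be a highest weight vector. Put
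\begin{equation}\label{eq:f}
f(g)=v^*(gv) \qquad (g\in G).
\end{equation}
This is a non-zero holomorphic function. It transforms by a character of $B$ on the left and by a character of $H$ on the right.

\begin{lemma}\label{lem:escape}
For every non-negative $\beta\in C_c^\infty(G)$,
$$ a_\beta(g)=\int_G\beta(\gamma)\log|f(\gamma g)|^2\,d\gamma $$
is an escape function for $G/H$.
\end{lemma}

\begin{proof}
The function $\log|f|^2$ is plurisubharmonic and locally integrable. So $a_\beta$ is smooth and satisfies (E2). Right translation by an element of $H$ changes $a_\beta$ by an additive constant, so its left derivatives are right $H$-invariant.

A left derivative of order $\geq1$ has the form $g\mapsto I(gv)$, where
$$ I(w)=\int_G\beta'(\gamma)\log|v^*(\gamma w)|^2\,d\gamma,\qquad \beta'\in C_c^\infty(G),\qquad \int_G\beta'=0. $$
The last condition makes $I(w)$ invariant under scaling of $w$. As $V$ is irreducible, the functions $\gamma\mapsto v^*(\gamma w)$ with $\|w\|=1$ form a compact family of non-zero holomorphic functions. By the sub-mean value inequality, the logarithms of their absolute values form a bounded set in $L^1_{\mathrm{loc}}(G)$. Hence $I$ is bounded, which proves (E1).

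For $\operatorname{Re}s$ large, $|f|^{2s}$ is twice continuously differentiable. Under $B$ it transforms on the left by a character whose differential is linear in $s$. The usual formula for the Casimir operator on a highest weight vector gives
$$ \Omega|f|^{2s}=q(s)\,|f|^{2s}, $$
with a polynomial $q$ such that $q(0)=0$. By analytic continuation this is an identity of distributions for all $\operatorname{Re}s>0$. As $s\downarrow0$ we have $(|f|^{2s}-1)/s\to\log|f|^2$ in $L^1_{\mathrm{loc}}(G)$. Therefore $\Omega\log|f|^2=q'(0)$. Since $\Omega$ commutes with translations, (E3) follows.
\end{proof}

Let $H_f$ be the group of all $h\in G$ such that right translation by $h$ preserves the zero set of $f$. It is an algebraic subgroup containing $H$. Denote its Lie algebra by $\fh_f$.

\begin{theorem}\label{thm:invariance}
Let $\calE\subseteq L^2(G/H,\omega)$ be an irreducible subrepresentation. Then
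$$ \phi(g\exp\eta)=\phi(g) \qquad (\phi\in\calE^\infty,\ g\in G,\ \eta\in\fh_f^\perp). $$
\end{theorem}

\begin{proof}
Let $\phi\in\calE^\infty$, let $w\in\calH_\omega$ be a unit vector, and put
$$ \xi=\sum_j\ip{\partial_j\phi(e)}{w}\,X_j\in\fg. $$
Extend $w$ to an orthonormal basis of $\calH_\omega$ and expand the integrand of \eqref{eq:virial} at $g=e$ in this basis. All terms are non-negative, and the term belonging to $w$ is $\partial_\xi\overline\partial_\xi a(e)$. By Proposition~\ref{prop:identity} and Lemma~\ref{lem:escape} we obtain $\partial_\xi\overline\partial_\xi a_\beta(e)=0$ for all $\beta$.

This says that the Laplacian of $\log|f|^2$ along the holomorphic curves $z\mapsto\gamma\exp(z\xi)$ is zero as a distribution on $G$. On each curve where $f$ is not identically zero, this Laplacian is a positive measure with an atom at every zero of $f$. By Fubini's theorem, $z\mapsto f(\gamma\exp(z\xi))$ has no zeros for almost every $\gamma$. By Hurwitz's theorem, for every $\gamma$ it has either no zeros or vanishes identically. Hence $\xi\in\fh_f$.

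For $\eta\in\fh_f^\perp$ it follows that $\ip{\partial_\eta\phi(e)}{w}=(\eta,\xi)=0$. As $w$ was arbitrary, $\partial_\eta\phi(e)=0$. The same argument for the conjugate representation $\overline\calE\subseteq L^2(G/H,\overline\omega)$ gives $\overline\partial_\eta\phi(e)=0$. So the derivative of $\phi$ at $e$ in the direction $\eta$ vanishes. Now apply this to all left translates of $\phi$.
\end{proof}

\section{The discrete spectrum}\label{sec:discrete}

We now prove Theorem~\ref{thm:A}. Because $\omega$ is arbitrary, induction in stages allows us to enlarge $H$. Theorem~\ref{thm:invariance} is therefore needed only for parabolic and reductive subgroups.

\begin{theorem}\label{thm:discrete}
For an algebraic subgroup $H\subseteq G$ and a unitary representation $\omega$ of $H$, the following are equivalent:
\begin{enumerate}
\item $L^2(G/H,\omega)$ has an irreducible subrepresentation.
\item $H$ is parabolic, and $\omega$ has an irreducible subrepresentation which is trivial on the unipotent radical of $H$.
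\end{enumerate}
\end{theorem}

\begin{proof}
Parabolic induction preserves finite length, so (2) implies (1). For the converse we use induction on $\dim G$. Let $\calE$ be an irreducible subrepresentation. The case $H=G$ is trivial, so assume $H\neq G$.

\emph{Case 1: $H$ is contained in a proper parabolic subgroup $Q=MN$.} Put $\omega_1=\Ind_H^Q\omega$, so that $\calE\subseteq L^2(G/Q,\omega_1)$. Choose $V$ and $v$ such that $Q$ is the full stabilizer of $\C v$, and define $f$ by \eqref{eq:f}. The subset $\{f\neq0\}$ of $G/Q$ is affine, and it is a union of translates of the projective variety $H_f/Q$. Hence $\fh_f=\fq$ and $\fh_f^\perp=\fn$.

Choose $\phi\in\calE^\infty$ with $\phi(e)\neq0$. By Theorem~\ref{thm:invariance}, applied to $(Q,\omega_1)$, the vector $\phi(e)$ is fixed by $N$. Lemma~\ref{lem:recurrence} gives $N\subseteq H$ and
$$ \omega_1^N\simeq L^2\big(M/(M\cap H),\omega^N\big). $$
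Evaluation at $e$ maps $\calE^\infty$ to the smooth vectors of $\omega_1^N$. It intertwines the action of $\calZ(G)$ with that of its image under the Harish-Chandra homomorphism $\calZ(G)\to\calZ(M)$. Since $\calZ(M)$ is finite over this image, $\phi(e)$ is $\calZ(M)$-finite. So $\omega_1^N$ has an irreducible subrepresentation.

By the induction hypothesis, $M\cap H$ is parabolic in $M$, and $\omega^N$ has an irreducible subrepresentation which is trivial on the unipotent radical of $M\cap H$. As $H=(M\cap H)N$, this is (2).

\emph{Case 2: $H$ is contained in no proper parabolic subgroup.} We derive a contradiction. By the Borel--Tits theorem \cite[\S30.3]{Hum75}, an algebraic subgroup with non-trivial unipotent radical lies in a proper parabolic subgroup. Thus every algebraic subgroup containing $H$ is reductive. The connected center $Z$ of $G$ acts on $\calE$ by scalars, so $Z\subseteq H$ by Lemma~\ref{lem:recurrence}.

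The variety $G/H$ is affine of positive dimension. So there is a non-trivial irreducible representation $V$ with a non-zero $H$-fixed vector $v$. It is trivial on $Z$, hence $\dim V>1$. A regular function on $G$ without zeros is a multiple of a character, so the function $f$ in \eqref{eq:f} has zeros. Therefore $H_f$ is a proper reductive subgroup, and
$$ \fg=\fh_f\oplus\fh_f^\perp,\qquad 0\neq\fh_f^\perp\subseteq[\fg,\fg]. $$
The subalgebra generated by $\fh_f^\perp$ is normalized by both summands, so it is a semisimple ideal. Let $S$ be the corresponding connected normal subgroup. By Theorem~\ref{thm:invariance}, the functions in $\calE^\infty$ are right $S$-invariant, and hence left $S$-invariant. Lemma~\ref{lem:recurrence} gives $S\subseteq H$. This contradicts $\fh_f\cap\fh_f^\perp=0$.
\end{proof}

The theorem also applies to branching problems.

\begin{corollary}
Let $G$ be an algebraic subgroup of a complex reductive group $G'$, and let $\sigma$ be a unitary representation of a parabolic subgroup $Q'\subseteq G'$. If some $G$-orbit in $G'/Q'$ is not closed, then $(\Ind_{Q'}^{G'}\sigma)|_G$ has no irreducible subrepresentation. In particular, if $G$ is simple, a tensor product of two representations unitarily induced from proper parabolic subgroups has no irreducible subrepresentation.
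\end{corollary}

\begin{proof}
The points of $G'/Q'$ with parabolic stabilizer in $G$ form the closed subvariety $G\cdot(G'/Q')^B$. By assumption it is proper, so it has measure zero. By Mackey's subgroup theorem, the restriction is a direct integral of representations induced from non-parabolic algebraic subgroups. None of these has a non-zero smooth $\calZ(G)$-finite vector, so neither has the direct integral. For the last claim take $G'=G\times G$, and note that a simple group is not transitive on a product of two non-trivial flag varieties.
\end{proof}

\begin{remark}\label{rem:KKOS}
Call $\eta\in\fg$ weakly elliptic if its eigenvalues in a faithful algebraic representation are purely imaginary. For unimodular real spherical spaces it is conjectured in \cite{KKOS20} that $L^2(G/H)$ has discrete series if and only if the weakly elliptic elements have an interior point in $\fh^\perp$.

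For complex $G$ and $H$, this condition holds exactly when $H$ is parabolic. Indeed, if it holds, the holomorphic polynomials $\tr((i\eta)^k)$, $k\geq1$, are real on an open subset of $\fh^\perp$, so they vanish on $\fh^\perp$. Then $\fh^\perp$ is isotropic, hence an ideal of $\fh$, and it consists of nilpotent elements. It is thus orthogonal to some Borel subalgebra, which lies in $\fh$. The converse is clear. So Theorem~\ref{thm:discrete} proves the conjectured criterion for all complex homogeneous spaces.
\end{remark}

\section{The support of the Plancherel measure}\label{sec:support}

In this section we prove Theorem~\ref{thm:B}. We map $X=G/H$ to a projective space and use Theorem~\ref{thm:discrete} to show that the whole support comes from the closed orbit. Write $\calH=L^2(X,\omega)$ and let $\pi$ denote the action of $G$ on $\calH$.

\subsection{The local structure theorem}\label{sec:local}

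Let $V$, $v$ and $v^*$ be as in Section~\ref{sec:general}, and consider the equivariant map
$$ F:X\to\PP(V),\qquad gH\mapsto\C gv. $$
Let $P=LU$ be the stabilizer of $\C v^*$, with $T\subseteq L$. The lowest weight line $x_0\in\PP(V)$ has stabilizer $\overline P=L\overline U$, and $Gx_0$ is the only closed orbit in $\PP(V)$. Put $\PP^\circ=\{v^*\neq0\}\subseteq\PP(V)$, so that $Gx_0\cap\PP^\circ=Ux_0$.

By the local structure theorem \cite{BLV86} (see also \cite[\S2]{Kno94}), there is an $L$-stable affine subspace $\Sigma\subseteq\PP^\circ$ through $x_0$ such that the action map $U\times\Sigma\to\PP^\circ$ is an isomorphism. Projection to the first factor is a $P$-equivariant map
$$ r:\PP^\circ\to P/L\simeq U. $$
With $Y=F^{-1}(\Sigma)$, the dense open set $F^{-1}(\PP^\circ)\subseteq X$ is isomorphic to $U\times Y$. In particular, $Y$ is smooth and irreducible.

By means of $r\circ F$, the space $\calH$ is a $P$-system over $P/L$. Let $(\kappa,\calK)$ be the representation of $L$ which corresponds to it under (S1). Thus $\calK$ is the space of square-integrable sections over $Y$, and $\calH=L^2(U)\otimes\calK$. The group $U$ acts by left translation on the first factor, and
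\begin{equation}\label{eq:Laction}
\pi(l)(\varphi\otimes k)=\delta(l)^{-1/2}\,\varphi(l^{-1}\,\cdot\,l)\otimes\kappa(l)k,\qquad \delta(l)=\big|{\det}_\R\Ad(l)|_\fu\big| \qquad (l\in L).
\end{equation}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
We have $\calH\prec\Ind_{\overline P}^G\kappa$.
\end{proposition}

\begin{proof}
By means of $F$, the space $\calH$ is a $G$-system over $\PP(V)$. Let $\mathcal A$ be the image of $C(\PP(V))\rtimes G$ in the bounded operators on $\calH$. Since $\PP(V)$ is compact, $\mathcal A$ contains $\pi(C^*(G))$.

Let $\tau\prec\calH$ be an irreducible representation of $G$, that is, an irreducible representation of $\pi(C^*(G))$. An irreducible representation of a $C^*$-subalgebra is contained in the restriction of some irreducible representation of the ambient algebra \cite[2.10.2]{Dix77}. So there is an irreducible $G$-system $\Pi$ over $\PP(V)$ such that $\Pi\prec\calH$ as systems and $\tau$ is a subrepresentation of $\Pi$.

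By (S2), $\Pi=\Ind_{G_x}^G\sigma$ for a point $x\in\PP(V)$ and an irreducible unitary representation $\sigma$ of $G_x$. By Theorem~\ref{thm:discrete}, the group $G_x$ is parabolic and $\sigma$ is trivial on its unipotent radical. The orbit $Gx$ is therefore closed. We may assume that $x=x_0$ and that $\sigma$ is a representation of $L$.

The complement of $\PP^\circ$ is null for both $\Pi$ and $\calH$. Restrict both systems to $P$ and to $\PP^\circ$, and push them forward along $r$. By (S3) we get $\Pi\prec\calH$ as $P$-systems over $P/L$. These two systems are induced from $\sigma$ and $\kappa$, so $\sigma\prec\kappa$ by (S1). Hence
\[ \tau\subseteq\Ind_{\overline P}^G\sigma\prec\Ind_{\overline P}^G\kappa.\qedhere \]
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
We have $\Ind_{\overline P}^G\kappa\prec\calH$.
\end{proposition}

\begin{proof}
Choose a one-parameter subgroup $z_t$ of the center of $L$ such that $\Ad(z_t)\to0$ on $\fu$ as $t\to\infty$. It contracts $\PP^\circ$ to $x_0$, uniformly on compact sets. Let $k\in\calK$ have compact support in $Y$, let $\varphi\in C_c(U)$ have integral $1$, and put $w=\varphi\otimes k$. The image $C$ of the support of $w$ under $F$ is a compact subset of $\PP^\circ$. Set $w_t=\delta(z_t)^{-1/2}\pi(z_t)w$. We claim that for $\psi\in C_c(G)$
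\begin{equation}\label{eq:limit}
\lim_{t\to\infty}\ip{\pi(\psi)w_t}{w_t}=\int_L\int_{\overline U}\psi(l\overline u)\,\delta(l)^{-1/2}\ip{\kappa(l)k}{k}\,d\overline u\,dl.
\end{equation}

An element $g$ in the support of $\psi$ contributes only if $gz_tC$ meets $z_tC$. For large $t$ such elements are close to $\overline P$, so they lie in a fixed compact subset of $UL\overline U$. On this set $dg=\delta(l)^{-1}du\,dl\,d\overline u$. After the substitution $u\mapsto z_tuz_t^{-1}$ we obtain
$$ \ip{\pi(\psi)w_t}{w_t}=\int\psi(z_tuz_t^{-1}l\overline u)\,\ip{\pi(ul\,z_t^{-1}\overline uz_t)w}{w}\,\delta(l)^{-1}\,du\,dl\,d\overline u. $$
Here $l$ and $\overline u$ stay in compact sets, and $z_t^{-1}\overline uz_t\to e$ uniformly. The matrix coefficient vanishes unless $ul\,z_t^{-1}\overline uz_tC$ meets $C$. Since $U$ acts properly on $\PP^\circ$, the variable $u$ also stays in a compact set. We may therefore pass to the limit under the integral. By \eqref{eq:Laction},
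$$ \int_U\ip{\pi(ul)w}{w}\,du=\delta(l)^{1/2}\ip{\kappa(l)k}{k}, $$
and \eqref{eq:limit} follows.

The functions
$$ \Phi_{\psi,k}(g)=\int_L\int_{\overline U}\psi(gl\overline u)\,\delta(l)^{-1/2}\kappa(l)k\,d\overline u\,dl $$
span a dense subspace of $\Ind_{\overline P}^G\kappa$. If $\psi$ is replaced by $\psi^**\psi_1*\psi$ with $\psi_1\in C_c(G)$, the right hand side of \eqref{eq:limit} unfolds to $\ip{\psi_1*\Phi_{\psi,k}}{\Phi_{\psi,k}}$. Likewise $\|\pi(\psi)w_t\|\to\|\Phi_{\psi,k}\|$. So the positive functional on $C^*(G)$ defined by $\Phi_{\psi,k}$ is the pointwise limit of those defined by the vectors $\pi(\psi)w_t\in\calH$. This proves the proposition.
\end{proof}

\subsection{Reduction to a torus}

It remains to choose $V$ so that $\kappa$ can be computed. The following lemma is well known, see \cite[\S2]{Kno94}.

\begin{lemma}\label{lem:torus}
One can choose $V$ and $v$ such that $[L,L]$ acts trivially on $Y$.
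\end{lemma}

\begin{proof}
The product of two functions of the form \eqref{eq:f} is again of this form, and its parabolic subgroup is the intersection of the two given ones. So we can choose $(V,v)$ such that $P$ is contained in the parabolic subgroup of every other choice.

For an algebraic character $\theta$ of $H$, let $\mathcal R_\theta$ be the space of regular functions on $G$ which transform by $\theta$ under right translation. In every irreducible submodule of $\mathcal R_\theta$ the highest weight line is $P$-stable, so it is the whole space of $U$-fixed vectors. Hence $[L,L]$ acts trivially on $\mathcal R_\theta^U$.

By Chevalley's theorem $X$ embeds equivariantly into a projective space. So every rational function $b$ on $X$ is a quotient of two elements of some $\mathcal R_\theta$. If $b$ is $U$-invariant, then $\{s\in\mathcal R_\theta:bs\in\mathcal R_\theta\}$ is a non-zero $U$-module and contains a non-zero fixed vector. Thus $b$ is a quotient of two elements of $\mathcal R_\theta^U$. It follows that $[L,L]$ acts trivially on $\C(X)^U=\C(Y)$.
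\end{proof}

Fix $V$ as in this proof. Let $L_0$ be the kernel of the action of $L$ on $Y$, and put $A_X=L/L_0$. The torus $A_X$ acts freely on a dense open subset of $Y$. We replace $(H,\omega)$ by a conjugate so that the base point lies in this subset. Then $P\cap H=L_0$.

\begin{theorem}\label{thm:support}
The representations $L^2(G/H,\omega)$ and $\Ind_{L_0\overline U}^G(\omega|_{L_0}\otimes1)$ are weakly equivalent.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:upper} and \ref{prop:lower}, it suffices to show that $\kappa$ is a multiple of $\Ind_{L_0}^L(\omega|_{L_0})$. Decomposing $Y$ into $L$-orbits writes $\kappa$ as a direct integral of the representations $\Ind_{L_0}^L\omega_y$, where $\omega_y(l)=\omega(g^{-1}lg)$ for $y=gH$.

Since $L_0$ is reductive, the fixed point set $X^{L_0}$ is smooth. Its tangent space $(\fg/\fg_x)^{L_0}$ at $x$ is the image of $\fg^{L_0}$. So the orbits of the centralizer $Z_G(L_0)$ in $X^{L_0}$ are open. The connected set $Y\subseteq X^{L_0}$ therefore lies in the orbit of the base point. We can thus take $g\in Z_G(L_0)$, and then $\omega_y=\omega|_{L_0}$.
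\end{proof}

For $\chi\in\widehat A_X$ write $\pi_\chi=\Ind_{\overline P}^G\chi$.

\begin{corollary}\label{cor:scalar}
The support of $L^2(G/H)$ is the set of irreducible summands of the representations $\pi_\chi$, $\chi\in\widehat A_X$.
\end{corollary}

\begin{proof}
By the theorem, $L^2(G/H)$ is weakly equivalent to $\int^\oplus\pi_\chi\,d\chi$. For $\psi\in C^*(G)$, the operators $\pi_\chi(\psi)$ in the compact picture are compact, depend norm continuously on $\chi$, and tend to zero at infinity. Hence the support of the integral is the union of the supports of the $\pi_\chi$.
\end{proof}

\begin{example}[Generalized Whittaker spaces]\label{ex:Whittaker}
The stabilizer in $B$ of a generic point of $X$ is conjugate to $B\cap L_0$. If it is diagonalizable, then $P=B$ and $L_0\subseteq T$.
\begin{enumerate}
\item If $H$ is unipotent, then $L_0$ is trivial. For every $\omega\neq0$, the support of $L^2(G/H,\omega)$ is the whole tempered dual of $G$.
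\item Let $G=\Sp(2n,\C)$, let $N$ be the unipotent radical of the Siegel parabolic subgroup, and let $\psi$ be a non-degenerate unitary character of $N$. Take $H=\mathrm O(n,\C)N$ and $\omega=\tau\otimes\psi$, with $\tau$ any unitary representation of $\mathrm O(n,\C)$. Then $L_0=\{\pm1\}^n$. The support consists of the principal series induced from those $\chi\in\widehat T$ whose restriction to $L_0$ occurs in $\tau$.
\end{enumerate}
\end{example}

\section{The Plancherel formula for spherical spaces}\label{sec:spherical}

In this section $X=G/H$ is spherical and carries an invariant measure. It is then a unimodular real spherical space in the sense of \cite{DKKS21}, and it is quasi-affine.

\subsection{The Bernstein decomposition}

Let $S$ be the set of spherical roots of $X$. For $I\subseteq S$ there is a boundary degeneration $X_I=G/H_I$. It is a spherical space whose set of spherical roots is $I$. Its Lie algebra $\fh_I$ is a limit of conjugates of $\fh$, so it is a complex subalgebra. The group $H_I$ is normalized by a certain real split torus $A_I$, and $X_\emptyset=G/L_0\overline U$.

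The right action of $A_I$ decomposes $L^2(X_I)$ into representations $\Ind_{H_IA_I}^G\nu$ with unitary characters $\nu$. The direct integral of their discrete parts is denoted by $L^2(X_I)_{\mathrm{td}}$. The main theorem of \cite{DKKS21} states that the Bernstein morphisms give a bounded surjective $G$-equivariant map
\begin{equation}\label{eq:Bernstein}
\bigoplus_{I\subseteq S}L^2(X_I)_{\mathrm{td}}\longrightarrow L^2(X).
\end{equation}
(For general real groups each $I$ contributes finitely many real orbits; here there is only one.) The closure of the image of $L^2(X_\emptyset)_{\mathrm{td}}=L^2(X_\emptyset)$ is the \emph{most continuous part} $L^2_{\mathrm{mc}}(X)$.

\begin{theorem}\label{thm:spherical}
We have $L^2(X_I)_{\mathrm{td}}=0$ for all $I\neq\emptyset$, and hence $L^2(X)=L^2_{\mathrm{mc}}(X)$. In particular, $L^2(X)$ is unitarily equivalent to a subrepresentation of $\int^\oplus_{\widehat A_X}\pi_\chi\,d\chi$.
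\end{theorem}

\begin{proof}
Suppose that $\Ind_{H_IA_I}^G\nu$ has an irreducible subrepresentation. The normalizer $Q$ of $\fh_I$ in $G$ is a complex algebraic subgroup containing $H_IA_I$. Induction in stages and Theorem~\ref{thm:discrete} show that $Q$ is parabolic.

The normalizer of a spherical subalgebra is abelian modulo that subalgebra \cite{BP87}. Hence $\fh_I\supseteq[\fq,\fq]$, and $H_I$ contains a maximal unipotent subgroup of $G$. Such a space has no spherical roots, so $I=\emptyset$. The other claims follow from \eqref{eq:Bernstein} and the polar decomposition.
\end{proof}

\subsection{Multiplicities}

For a $B$-orbit $\mathcal O\subseteq X$, let $T_{\mathcal O}$ be the image of a stabilizer under the projection $B\to T$. For the open orbit this is $T_0=T\cap L_0$, and $A_X=T/T_0$. The orbit $\mathcal O$ has \emph{maximal rank} if $\dim T_{\mathcal O}=\dim T_0$. Let $W$ and $W_L$ be the Weyl groups of $G$ and $L$. We use two known results.
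\begin{enumerate}
\item[(M1)] (Knop \cite{Kno95}) The group $W$ acts transitively on the orbits of maximal rank, with $T_{w\cdot\mathcal O}=wT_{\mathcal O}w^{-1}$. The stabilizer of the open orbit is $W_X\ltimes W_L$.
\item[(M2)] (Kuit--Sayag \cite{KS22}, specialized to complex groups) For almost every $\chi\in\widehat A_X$, the multiplicity of $\pi_\chi$ in $L^2_{\mathrm{mc}}(X)$ is the number of orbits $\mathcal O$ such that $T_{\mathcal O}$ has the same Lie algebra as $T_0$ and $\chi$ is trivial on $T_{\mathcal O}$.
\end{enumerate}

\begin{corollary}\label{cor:mult}
We have $\displaystyle L^2(X)\simeq\int^\oplus_{\widehat A_X/W_X}\pi_\chi\,d\chi$.
\end{corollary}

\begin{proof}
Let $W'\subseteq W$ be the stabilizer of the Lie algebra of $T_0$. Since $X$ is quasi-affine, the roots orthogonal to all characters of $A_X$ are exactly the roots of $L$ \cite[\S3]{Kno94}. So for almost every $\chi\in\widehat A_X$, the stabilizer of $\chi$ in $W$ is $W_L$ and $\pi_\chi$ is irreducible. Moreover, for $\chi'\in\widehat A_X$ we then have $\pi_{\chi'}\simeq\pi_\chi$ if and only if $\chi'\in W'\chi$.

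By Theorem~\ref{thm:spherical}, (M1) and (M2), the multiplicity of $\pi_\chi$ in $L^2(X)$ is
$$ \#\big\{w\in W'/(W_X\ltimes W_L):w^{-1}\chi\in\widehat A_X\big\}. $$
This is the number of $W_X$-orbits in $W'\chi\cap\widehat A_X$, which is the multiplicity of $\pi_\chi$ in the direct integral.
\end{proof}

\begin{remark}\label{rem:SV}
The dual group $G_X^\vee$ of \cite{SV17}, when it is defined, has the dual of $A_X$ as a maximal torus and $W_X$ as its Weyl group. The Weil group of $\C$ is $\C^\times$. So $\widehat A_X/W_X$ is the set of conjugacy classes of tempered parameters $\C^\times\to G_X^\vee$. For generic $\chi$, the representation $\pi_\chi$ is attached to the Arthur parameter
$$ \C^\times\times\SL(2,\C)\to G_X^\vee\times\SL(2,\C)\to G^\vee, $$
in which $\SL(2,\C)$ is principal in $L^\vee$. Thus Theorem~\ref{thm:spherical} gives the decomposition of $L^2(X)$ over $X$-distinguished Arthur parameters conjectured in \cite[\S16.2]{SV17}. Corollary~\ref{cor:mult} adds that almost every such parameter contributes exactly once.
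\end{remark}

\end{document}
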